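\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\TT}{\mathcal T}
\newcommand{\simp}{\mathcal S}

\begin{document}

\title{Improved bounds for binary space partitions\\ in four and higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Paterson and Yao proved in 1990 that any $n$ non-intersecting $(d-1)$-simplices in $\RR^d$, $d\ge 3$, have a binary space partition of size $O(n^{d-1})$, and that this is tight for $d=3$. We show that it is not tight in any higher dimension. For every $d\ge 4$ and $\eps>0$ there is a binary space partition of size
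\[ O\big(n^{d-1-\frac{1}{6d-5}+\eps}\big). \]
In particular, size $O(n^{2.95})$ suffices for $n$ disjoint tetrahedra in $\RR^4$. Nothing is assumed about the shapes, orientations, or coordinates of the simplices.

We obtain the same exponent for two related problems: (i) decomposing the complement of $n$ arbitrary flats of codimension two into convex cells of constant complexity, and (ii) decomposing a polyhedron bounded by $n$ simplices into convex pieces. We also give a corresponding bound for simplices of any dimension $k\ge2$.

The main step shows that a small set of hyperplanes separates almost every $(d-1)$-tuple of flats of codimension two on the vertical line that meets them all. We combine this with cuttings, the zone theorem, and a recursion based on partitions of constant size.
\end{abstract}

\section{Introduction}

Binary space partitions were introduced by Fuchs, Kedem, and Naylor \cite{FKN80} for hidden-surface removal, and have since become a standard tool in computer graphics, solid modeling, and geometric searching. The study of their worst-case size was begun by Paterson and Yao \cite{PY90}. Tight bounds are now known for disjoint segments in the plane \cite{Toth11}, for several classes of axis-parallel objects \cite{DMS04,PY92}, and for uncluttered scenes \cite{dB00}; see the survey by T\'oth \cite{Toth05}. Much less is known about general objects beyond three dimensions, and these are our subject.

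Let $\simp$ be a set of $n$ simplices in $\RR^d$. A \emph{binary space partition} (BSP) for $\simp$ is a binary tree whose nodes are open convex cells. The root is $\RR^d$, each internal node is cut by a hyperplane into its two children, and no leaf meets a member of $\simp$. An internal node stores the fragments of simplices that lie in its cell and on its hyperplane. The \emph{size} of the BSP is the number of nodes plus the number of stored fragments. For $(d-1)$-simplices with pairwise disjoint relative interiors, and $d\ge 3$, Paterson and Yao \cite{PY90} constructed a BSP of size
\begin{equation}\label{eq:PY}
O(n^{d-1}).
\end{equation}
They also showed that \eqref{eq:PY} is tight for $d=3$. Their lower bound, like Chazelle's earlier one for convex decompositions \cite{Cha84}, uses two families of lines that run very close to the two rulings of a hyperbolic paraboloid.

Whether \eqref{eq:PY} is tight for $d\ge4$ has remained open. To our knowledge, the best published bounds in these dimensions are still $\Omega(n^2)$ and $O(n^{d-1})$. We answer the question in the negative for every $d\ge 4$. Throughout the paper we write
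\[ \gamma_d = d-1-\frac{1}{6d-5}. \]

\begin{theorem}\label{th:main}
Let $d\ge 4$, let $\eps>0$, and let $\simp$ be a set of $n$ simplices of dimension $d-1$ in $\RR^d$ with pairwise disjoint relative interiors. Then $\simp$ has a BSP of size $O(n^{\gamma_d+\eps})$, where the implied constant depends only on $d$ and $\eps$.
\end{theorem}

\paragraph{Remarks.}
(1) We have $\gamma_4=56/19<2.95$, so disjoint tetrahedra in $\RR^4$ always have a BSP of strongly subcubic size.
\medskip

\noindent (2) The simplices may be arbitrarily thin and arbitrarily close to each other, and their coordinates are arbitrary real numbers.
\medskip

\noindent (3) We do not determine the correct exponent, and we have no reason to think that $\gamma_d$ is optimal. In $\RR^4$ the exponent is now known to lie between $2$ and $56/19$.
\medskip

The difficulty in building a BSP lies in the $(d-2)$-faces of the simplices. Once a cell avoids these faces, each simplex that meets it can serve as a cut that harms no other simplex; these are the \emph{free cuts} of \cite{PY90}. The obvious way to avoid $n$ flats of codimension two is to erect a vertical hyperplane through each of them. This creates $\Theta(n^{d-1})$ cells, roughly one for each ``stack'' of $d-1$ flats that meet a common vertical line. Curved cells can do much better, by Guth's polynomial partitioning theorem for varieties \cite{Guth15}, but the cells of a BSP have to be convex.

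We show that a few non-vertical hyperplanes pass between the lowest and the highest flat of almost every stack. After we cut along these hyperplanes, most stacks no longer matter. For $d=3$ a stack consists of two lines, and no such statement can hold. For $d\ge 4$ every stack has a \emph{middle} flat, and we take hyperplanes through a sample of middle flats. The pair of hyperplanes used in the central step (Lemma~\ref{le:tent}) is a geometric form of McCormick's envelope of a bilinear function \cite{McC76}. The rest of the proof uses the sampling technique of Clarkson and Shor \cite{CS89}, and the idea, familiar from Chazelle's hierarchical cuttings \cite{Cha93}, of charging a subdivision of a simplex to the vertices inside it.
\medskip

\noindent{\bf Flats of codimension two.}
By a \emph{decomposition} of $\RR^d$ we mean a finite family of pairwise disjoint cells whose closures cover $\RR^d$, where each cell is an intersection of at most $d+2$ open half-spaces. We derive Theorem~\ref{th:main} from the following result, which needs no disjointness assumption.

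\begin{theorem}\label{th:flats}
Let $d\ge4$, and let $\FF$ be a set of $n\ge 2$ flats of dimension $d-2$ in $\RR^d$. Then $\RR^d$ has a decomposition into $O(n^{\gamma_d}\log^{6d}n)$ cells, none of which meets a flat of $\FF$.
\end{theorem}

\noindent{\bf An application: convex decomposition.}
A polyhedron in $\RR^3$ with $n$ edges may require $\Omega(n^2)$ convex pieces \cite{Cha84}. In $\RR^d$, the bound \eqref{eq:PY} shows that $O(n^{d-1})$ pieces suffice for a polyhedron bounded by $n$ simplices. Theorem~\ref{th:main} lowers this to $O(n^{\gamma_d+\eps})$ for all $d\ge4$. This and other consequences are given in Section~\ref{sec:app}.

\section{Geometric preliminaries}\label{sec:pre}

This section collects the standard tools that we need and fixes our notation for flats. The dimension $d\ge 4$ is a constant, on which all implied constants may depend, and we put $D=d-1\ge3$. General background can be found in \cite{Mat02}.

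\paragraph{Cuttings and nets.}
We use the weighted form of the cutting lemma.

\begin{theorem}[Cutting lemma \cite{CF90,Mat91}]\label{th:cut}
Let $\GG$ be a finite set of hyperplanes in $\RR^D$ with nonnegative weights of total $w$, let $Q$ be a box, and let $t\ge1$. Then $Q$ can be divided into $O(t^D)$ simplices so that the hyperplanes meeting the interior of any one simplex have total weight at most $w/t$.
\end{theorem}

The condition that a flat meets an intersection of $d+2$ open half-spaces is semialgebraic of bounded complexity. It therefore defines a range space of bounded VC-dimension, and the theorem of Haussler and Welzl gives the following.

\begin{theorem}[$\eps$-net theorem \cite{HW87}]\label{th:net}
Let $\FF$ be a finite multiset of $(d-2)$-flats in $\RR^d$, and let $r\ge2$. There is a set $\FF_0\subseteq\FF$ of size $O(r\log r)$ such that every intersection of at most $d+2$ open half-spaces that avoids $\FF_0$ meets at most $|\FF|/r$ members of $\FF$.
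\end{theorem}

\paragraph{Arrangements.}
A set of hyperplanes in $\RR^m$ is \emph{simple} if any $m$ of them meet in exactly one point, called a \emph{vertex}, and no $m+1$ have a common point. The next two lemmas are well known, and we include their short proofs.

\begin{lemma}\label{le:tri}
Let $\sigma$ be a simplex in $\RR^D$, and let $\GG$ be a simple set of $m$ hyperplanes with $X$ vertices in the interior of $\sigma$. Then $\sigma$ can be divided into $O(1+m^{D-1}+X)$ simplices whose interiors avoid all hyperplanes of $\GG$.
\end{lemma}
\begin{proof}
Take the barycentric subdivision of the complex into which $\GG$ cuts $\sigma$. Each vertex of the complex lies on $O(1)$ hyperplanes of $\GG$ and facets of $\sigma$, so it belongs to $O(1)$ simplices. Each simplex contains such a vertex. A vertex on $\partial\sigma$ is determined by some facets of $\sigma$ and at most $D-1$ hyperplanes of $\GG$, so there are $O(1+m^{D-1})$ of these.
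\end{proof}

\begin{lemma}\label{le:zone}
Let $\GG$ be a simple set of $n$ hyperplanes in $\RR^m$, where $m\ge2$ is fixed. Let $G$ be any hyperplane, and let $1\le k\le n$. Call a vertex \emph{close} if it is joined to $G$ by a segment that meets at most $k$ of the hyperplanes of $\GG$ not containing the vertex. Then there are $O(kn^{m-1})$ close vertices.
\end{lemma}
\begin{proof}
By the zone theorem \cite{ESS93}, in an arrangement of $j$ hyperplanes the cells whose closures meet $G$ have $O(j^{m-1})$ vertices in total. (Each such cell is crossed by one of two nearby translates of $G$.) Following \cite{CS89}, keep each hyperplane of $\GG$ independently with probability $p=1/(2k)$. A close vertex becomes a vertex of such a cell with probability at least $p^m(1-p)^k\ge p^m/2$. The expected number of these vertices is $O((n/k)^{m-1})$, and the bound follows.
\end{proof}

\paragraph{The Loomis--Whitney inequality.}
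We need the following form of this inequality. To deduce it from the usual one, list each set in increasing order and project along each of the $j$ coordinates.

\begin{theorem}[Loomis--Whitney \cite{LW49}]\label{th:LW}
Let $j\ge2$, and let $\TT$ be a finite family of $j$-element sets. If the members of $\TT$ have altogether at most $N$ distinct subsets of size $j-1$, then $|\TT|^{j-1}\le N^j$.
\end{theorem}

\paragraph{Flats and stacks.}
Write the points of $\RR^d$ as $(x,z)$ with $x\in\RR^D$ and $z\in\RR$, and call the $z$-direction \emph{vertical}. A $(d-2)$-flat that contains no vertical line has the form
\[ F=\{(x,z)\mid \ell_F(x)=0,\ z=z_F(x)\}, \]
where $\ell_F$ and $z_F$ are affine functions on $\RR^D$ and $\ell_F$ is not constant. We fix one such pair of functions for each flat. The \emph{shadow} of $F$ is the hyperplane $\pi_F=\{\ell_F=0\}$ of $\RR^D$. A non-vertical hyperplane of $\RR^d$ is identified with the affine function of which it is the graph.

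A set $\FF$ of such flats is in \emph{general position} if their shadows are distinct and form a simple set, and if the $D$ flats through each vertex have distinct heights $z_F$ there. Any finite set of $(d-2)$-flats can be put in general position by an arbitrarily small perturbation. For a set $T\subset\FF$ of size $D-1$, we denote by $L_T$ the line in which the shadows of its flats meet.

\begin{definition}
A \emph{stack} is a set $U\subset\FF$ of size $D$. We denote by $p_U$ the vertex in which the shadows of its flats meet. A set $\HH$ of affine functions \emph{pierces} $U$ if some $h\in\HH$ satisfies
\[ \min_{F\in U}z_F(p_U)<h(p_U)<\max_{F\in U}z_F(p_U). \]
\end{definition}

\section{The main theorem}\label{sec:main}

We first derive Theorem~\ref{th:main} from Theorem~\ref{th:flats}, which is proved in Section~\ref{ssec:flats}. Applying Theorem~\ref{th:flats} to the net of Theorem~\ref{th:net} gives a cutting lemma for flats of codimension two.

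\begin{corollary}\label{co:cut}
Let $\eps>0$ and $r\ge2$. For every finite multiset $\FF$ of $(d-2)$-flats there is a decomposition of $\RR^d$ into $O_\eps(r^{\gamma_d+\eps})$ cells, each of which meets at most $|\FF|/r$ members of $\FF$. \hfill$\Box$
\end{corollary}

A decomposition need not be a BSP. Extending the facets of its cells to full hyperplanes turns it into one, but doing so independently at every step of a recursion would destroy the gain in the exponent. We therefore let all the pieces of one cell share the same continuation of the recursion.

\paragraph{Theorem \ref{th:main}.}
\emph{Let $d\ge 4$, let $\eps>0$, and let $\simp$ be a set of $n$ simplices of dimension $d-1$ in $\RR^d$ with pairwise disjoint relative interiors. Then $\simp$ has a BSP of size $O(n^{\gamma_d+\eps})$.}

\begin{proof}
We call the $(d-2)$-faces of the simplices \emph{ridges}. There are $dn$ of them, where a ridge is counted once for each simplex that has it as a face.

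\paragraph{Free cuts.}
A simplex $S\in\simp$ is \emph{free} in an open convex cell $K$ if $S$ meets $K$ but no ridge of $S$ does. In that case $K\cap\operatorname{aff}S$ lies in the relative interior of $S$. For any other $S'\in\simp$, the convex set $K\cap\operatorname{relint}S'$ then avoids $\operatorname{aff}S$. Hence, if we cut $K$ along $\operatorname{aff}S$, every simplex of $\simp$ meets at most one of the two resulting open cells, and $S$ meets neither. We call this a \emph{free cut}.

\paragraph{A hierarchy of cuttings.}
Fix a constant $r\ge 2$ so large that Corollary~\ref{co:cut}, applied with $\eps/3$, yields at most $r^{\gamma_d+2\eps/3}$ cells. We build an auxiliary tree in which each node $v$ carries a set $\EE_v$ of ridges. The root carries all of them, and $v$ is a leaf if $\EE_v$ is empty. Otherwise we apply the corollary to the affine hulls of the ridges in $\EE_v$. Each cell $\Delta_w$ of the decomposition gives a child $w$ of $v$, and $\EE_w$ consists of the ridges of $\EE_v$ that meet $\Delta_w$. The $O(1)$ hyperplanes that bound these cells are the \emph{walls} of $v$.

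At depth $i$ there are at most $r^{i(\gamma_d+2\eps/3)}$ nodes, each carrying at most $dn/r^i$ ridges. So the tree has depth $O(\log n)$, and
\begin{equation}\label{eq:sum}
\sum_v|\EE_v|\le\sum_{0\le i\le\log_r(dn)}dn\cdot r^{i(\gamma_d-1+2\eps/3)}=O\big(n^{\gamma_d+2\eps/3}\big).
\end{equation}

\paragraph{Constructing the BSP.}
We process pairs $(K,v)$, where $K$ is an open convex cell and every ridge that meets $K$ belongs to $\EE_v$. The first pair consists of $\RR^d$ and the root. A pair is processed in two steps.
\begin{enumerate}
\item Make free cuts in $K$ and in its resulting subcells, for as long as possible.
\item Cut each subcell $K'$ that still meets a simplex by all the walls of $v$. Each resulting piece $K''$ lies in $\Delta_w$ for some child $w$ of $v$. Process the pair $(K'',w)$.
\end{enumerate}
Every ridge that meets $K''$ belongs to $\EE_w$, as required. If $v$ is a leaf, then every simplex that meets $K$ is free, and no subcell survives the first step. The procedure thus ends with a BSP for $\simp$.

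\paragraph{Bounding the size.}
Call $(S,K',v)$ a \emph{live triple} if the second step is applied to $K'$ at the node $v$, and $S\in\simp$ meets $K'$. The second step creates $O(1)$ BSP nodes in $K'$, and splits $S\cap K'$ into $O(1)$ pieces. Each piece is stored on a wall, or is removed by a single free cut, or survives in a single live triple at the next level. Hence the size of the BSP is $O(n)$ plus $O(1)$ times the number of live triples.

In a live triple $S$ is not free in $K'$, so $S$ has a ridge in $\EE_v$. Thus, for a given $v$, there are at most $|\EE_v|$ choices of $S$. Fix $v$ and $S$, and let $\mathcal W$ be the set of the $O(\log n)$ walls of the proper ancestors of $v$. Every cut made on the way to $K'$ is either free or along a member of $\mathcal W$, and $K'$ lies in a single cell of the arrangement of $\mathcal W$.

Consider two distinct live triples $(S,K'_1,v)$ and $(S,K'_2,v)$. Neither of $K'_1,K'_2$ is an ancestor of the other in the BSP, so they are separated by the cut at their lowest common ancestor. This cut is not free, because $S$ meets both of its sides. Hence $K'_1$ and $K'_2$ lie in different cells of the arrangement of $\mathcal W$, which has $O(\log^d n)$ cells. By \eqref{eq:sum}, the number of live triples is
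\[ O\Big(\log^d n\cdot\sum_v|\EE_v|\Big)=O(n^{\gamma_d+\eps}). \qedhere \]
\end{proof}

\subsection{Decomposing the complement of the flats}\label{ssec:flats}

The proof of Theorem~\ref{th:flats} rests on the following lemma. It is the only place where we use $d\ge4$, and we prove it in Section~\ref{sec:pierce}.

\begin{lemma}\label{le:pierce}
Let $\FF$ be a set of $n>D$ flats of dimension $d-2$ in general position in $\RR^d$, and let $1\le r\le n$. There is a set $\HH$ of $O((r\log n)^{2D})$ affine functions that pierces all but $O(n^D/r)$ of the stacks.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th:flats}]
By adding flats, we may assume that $n$ is large. For now we also assume that $\FF$ is in general position, and we decompose only $Q\times\RR$, for an arbitrary box $Q\subset\RR^D$. Apply Lemma~\ref{le:pierce} with $r=n^{1/(6D+1)}$. Let $W=\Theta((r\log n)^{2D})$ be the resulting upper bound on $|\HH|$, and put $k=n/W^2$. For large $n$ we have $W\ge r$ and $1\le k\le n-1$.

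\paragraph{Slabs.}
Give each shadow weight $1$. For each pair $h,h'\in\HH$ with $h-h'$ not constant, give the hyperplane $\{h=h'\}$ weight $2k$. The total weight is at most $2n$. Theorem~\ref{th:cut}, with $t=2W^2$, divides $Q$ into $O(W^{2D})$ open simplices $\sigma$, each of which meets at most $k$ shadows and none of the hyperplanes $\{h=h'\}$. The functions of $\HH$ are therefore totally ordered over $\sigma$, and their graphs cut $\sigma\times\RR$ into at most $W+1$ open \emph{slabs}.

For a slab $\Delta$ over $\sigma$, let $\FF_\Delta$ be the set of flats that meet $\Delta$, so that $|\FF_\Delta|\le k$. Let $X_\Delta$ be the number of stacks $U\subseteq\FF_\Delta$ with $p_U\in\sigma$. Apply Lemma~\ref{le:tri} to $\sigma$ and the shadows of $\FF_\Delta$, and for each resulting open simplex $\sigma'$ form the cell $\Delta\cap(\sigma'\times\RR)$. This cell is an intersection of at most $d+2$ open half-spaces, and it avoids every flat of $\FF$. The total number of cells is
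\begin{equation}\label{eq:cells}
\sum_\Delta O\big(k^{D-1}+X_\Delta\big)=O\Big(W^3n^{D-1}+\sum_\Delta X_\Delta\Big).
\end{equation}

\paragraph{Bounding $\sum_\Delta X_\Delta$.}
Let $U$ be a stack with $p_U\in\sigma$. Let $c(U)$ be the number of pairs $(F,h)\in U\times\HH$ for which $h-z_F$ is not constant on $\pi_F$ and vanishes somewhere in $\pi_F\cap\sigma$. For every other pair, the sign of $h-z_F$ is constant on the convex set $\pi_F\cap\sigma$.

It follows that a flat of $U$ meets at most $1+c(U)$ slabs over $\sigma$, so $U$ contributes at most $1+c(U)$ to $\sum_\Delta X_\Delta$. If $c(U)=0$ and $U$ is pierced by some $h$, then two flats of $U$ lie on opposite sides of $h$ over all of $\sigma$. No slab meets both, so $U$ contributes nothing. Therefore
\begin{equation}\label{eq:X}
\sum_\Delta X_\Delta\le O(n^D/r)+2\sum_Uc(U).
\end{equation}

Fix a pair $(F,h)$ with $h-z_F$ not constant on $\pi_F$. Then $G=\{x\in\pi_F\mid h(x)=z_F(x)\}$ is a hyperplane in $\pi_F\cong\RR^{D-1}$, and the other shadows cut out a simple set of $n-1$ hyperplanes in $\pi_F$. If $(F,h)$ is counted in $c(U)$, then $p_U$ is joined to $G$ by a segment in $\pi_F\cap\sigma$, and this segment meets at most $k$ shadows. By Lemma~\ref{le:zone}, this happens for $O(kn^{D-2})$ stacks $U$. Summing over the at most $nW$ pairs gives
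\begin{equation}\label{eq:c}
\sum_Uc(U)=O\big(Wkn^{D-1}\big)=O(n^D/W).
\end{equation}
By \eqref{eq:cells}, \eqref{eq:X}, and \eqref{eq:c}, the number of cells is
\[ O\big(W^3n^{D-1}+n^D/r\big)=O\big(n^{D-\frac1{6D+1}}\log^{6D}n\big), \]
and $D-\frac1{6D+1}=\gamma_d$.

\paragraph{Removing the extra assumptions.}
Now let $\FF$ be arbitrary. Choose sets $\FF^{(j)}$ in general position that converge to $\FF$, and apply the above to $\FF^{(j)}$ and $Q=[-j,j]^D$. Describe each cell by $d+2$ strict inequalities $g>0$, where each $g$ is an affine function whose coefficient vector has length one. After passing to a subsequence, the number of cells is fixed and every $g$ converges to a nonzero affine function. Define the limit cells by the limiting strict inequalities, and discard the empty ones.

A point of a limit cell has a neighborhood that lies in the corresponding approximating cell for all large $j$. Hence the limit cells are pairwise disjoint and avoid the flats of $\FF$. Next, take a point at which none of the limit functions vanishes. For some cell, it lies in the closure of the approximating cell for infinitely many $j$. It thus satisfies the weak limiting inequalities of that cell, and so also the strict ones. The limit cells therefore cover $\RR^d$ outside finitely many hyperplanes, and they form the required decomposition.
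\end{proof}

\section{The number of unpierced stacks}\label{sec:pierce}

We now prove Lemma~\ref{le:pierce}. We regard a stack as a line $L_T$ together with one more flat, which passes between two flats of $T$. We show that on a typical line only $O(n/r)$ such flats give unpierced stacks.

\paragraph{Choosing the pivots.}
Let $T\subset\FF$ have size $D-1$, and let $A,C$ be distinct flats of $T$. Let $\Sigma(T,A,C)$ be the sequence of all flats $B\notin T$ with
\[ z_A(p)<z_B(p)<z_C(p),\qquad\text{where } p=p_{T\cup\{B\}}, \]
listed in the order of the points $p$ along $L_T$. These points are distinct, by general position.

Put $k=\lceil n/r\rceil$. Altogether, the sequences contain $O(n^D)$ runs of $k$ consecutive flats. A random sample of $O(r\log n)$ flats meets all these runs with positive probability. Fix such a nonempty set $R\subseteq\FF$, call its members \emph{pivots}, and put $\rho=|R|$.

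\paragraph{Choosing the hyperplanes.}
The non-vertical hyperplanes that contain a pivot $B$ are the functions $z_B+\lambda\ell_B$ with $\lambda\in\RR$. We call $\lambda$ the \emph{slope} of such a hyperplane. For another pivot $B'$ and a point $x\in\pi_{B'}\setminus\pi_B$, let
\[ s_{B,B'}(x)=\frac{z_{B'}(x)-z_B(x)}{\ell_B(x)}. \]
This is the slope of the hyperplane that contains $B$ and the point of $B'$ above $x$.

Fix $B\in R$, and consider the numbers $s_{B,B'}(p_{T\cup\{B'\}})$, for all $B'\in R\setminus\{B\}$ and all $T\subset\FF\setminus\{B,B'\}$ of size $D-1$. Counted with multiplicity, there are at most $\rho n^{D-1}$ of them. By taking quantiles, we choose a set $\Lambda_B\subset\RR$ of size at most $\rho^{2D-1}$ so that each component of $\RR\setminus\Lambda_B$ contains at most
\begin{equation}\label{eq:class}
\frac{\rho n^{D-1}}{\rho^{2D-1}}=\Big(\frac{n}{\rho^2}\Big)^{D-1}
\end{equation}
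of these numbers. We call these open intervals the \emph{classes} of $B$, and we set
\[ \HH=\{z_B+\lambda\ell_B\mid B\in R,\ \lambda\in\Lambda_B\}. \]
Then $|\HH|\le\rho^{2D}=O((r\log n)^{2D})$, as the lemma requires.

\paragraph{Special classes.}
Let $B\in R$, and let $Y\subset\FF\setminus\{B\}$ have size $D-2$. For each pivot $B'\notin Y\cup\{B\}$, remove from the line $L_{Y\cup\{B'\}}$ the point where $\ell_B=0$, and the points where $z_F=z_{B'}$ for some $F\in Y$. By general position, we remove at most $D-1$ points. We are left with at most $D$ open intervals of the line, which we call \emph{arcs}. The function $s_{B,B'}$ is continuous on each arc, so it maps the arc onto an interval (possibly a single point).

\begin{definition}
A class of $B$ is \emph{special for $Y$} if it is unbounded, or if its closure contains an endpoint of the image of an arc, for some pivot $B'\notin Y\cup\{B\}$.
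\end{definition}

For given $B$ and $Y$ there are $O(\rho)$ special classes. The other classes have the following property.
\begin{itemize}
\item[($*$)] Let $p$ be a point on an arc of $L_{Y\cup\{B'\}}$, and suppose that $s_{B,B'}(p)$ lies in a class that is not special for $Y$. Then for either endpoint $\lambda$ of this class there is a point $x\in L_{Y\cup\{B'\}}$ with $s_{B,B'}(x)=\lambda$, at which $\ell_B$ and all the functions $z_F-z_{B'}$, $F\in Y$, have the same signs as at $p$.
\end{itemize}
Indeed, the image of the arc of $p$ meets the class and has no endpoint in its closure. It therefore contains this closure, and we can take $x$ on the same arc as $p$.

Let $T\subset\FF$ have size $D-1$. A pivot $B\notin T$ is \emph{bad for $T$} if, for some pivot $B'\notin T\cup\{B\}$, the number $s_{B,B'}(p_{T\cup\{B'\}})$ lies in a class of $B$ that is special for $T\setminus\{E\}$ for every $E\in T$. Let $b_T$ be the number of pivots that are bad for $T$.

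\begin{lemma}\label{le:bad}
$\sum_Tb_T=O(n^{D-1})$.
\end{lemma}
\begin{proof}
Fix a pivot $B$. For a class $I$ of $B$, let $N_I$ be the number of sets $Y$ for which $I$ is special, so that $\sum_IN_I=O(\rho n^{D-2})$. Let $M_I$ be the number of sets $T$ for which $B$ is bad because of the class $I$. By \eqref{eq:class}, we have $M_I\le(n/\rho^2)^{D-1}$. The class $I$ is special for every $(D-2)$-element subset of such a set $T$, so Theorem~\ref{th:LW} gives $M_I^{D-2}\le N_I^{D-1}$. Hence
\[ M_I=M_I^{\frac1{D-1}}\,M_I^{\frac{D-2}{D-1}}\le\frac{n}{\rho^2}\,N_I. \]
Summing over $I$, we find that $B$ is bad for $O(n^{D-1}/\rho)$ sets $T$. Now sum over the $\rho$ pivots.
\end{proof}

\paragraph{Covering segments of a line.}
Fix $T$, $A$, and $C$. A point $x\in L_T$ is \emph{covered} if $z_A(x)<h(x)<z_C(x)$ for some $h\in\HH$, and a segment is covered if all its points are. For pivots $B_i$ in $\Sigma(T,A,C)$ we abbreviate
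\[ p_i=p_{T\cup\{B_i\}},\qquad z_i=z_{B_i},\qquad \ell_i=\ell_{B_i},\qquad s_{ij}=s_{B_i,B_j}(p_j). \]
The reflection $z\mapsto-z$ negates all heights and slopes and exchanges the roles of $A$ and $C$, so we may use it to halve the number of cases. We give two criteria for a segment to be covered.

\begin{lemma}\label{le:ray}
Let $B_0,B_1,B_2$ be pivots that appear in this order in $\Sigma(T,A,C)$. If the closed interval with endpoints $s_{10}$ and $s_{12}$ contains some $\lambda\in\Lambda_{B_1}$, then at least one of the segments $p_0p_1$ and $p_1p_2$ is covered.
\end{lemma}
\begin{proof}
Let $h=z_1+\lambda\ell_1\in\HH$. For $j=0,2$ we have
\[ h(p_j)-z_j(p_j)=(\lambda-s_{1j})\,\ell_1(p_j). \]
The function $\ell_1$ has opposite signs at $p_0$ and $p_2$, and $(\lambda-s_{10})(\lambda-s_{12})\le0$. So the two differences are both nonnegative or both nonpositive, and by reflection we may assume the former. Then $h>z_A$ at $p_0$ and at $p_2$, and hence on all of $p_0p_2$. The affine function $z_C-h$ is positive at $p_1$, because $h(p_1)=z_1(p_1)$. It is therefore positive on at least one of the two rays of $L_T$ that start at $p_1$.
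\end{proof}

\begin{lemma}\label{le:tent}
Let $B_1,B_2$ be distinct pivots in $\Sigma(T,A,C)$, let $E\in T$, and put $Y=T\setminus\{E\}$. Suppose that $s_{12}$ lies in a class of $B_1$, that $s_{21}$ lies in a class of $B_2$, and that neither class is special for $Y$. Then the segment $p_1p_2$ is covered.
\end{lemma}
\begin{proof}
At least one of $A$ and $C$ belongs to $Y$, and by reflection we may assume that $C$ does. The shadows of the flats of $Y$ meet in a two-dimensional plane $\Pi$, which contains the lines $L_T$, $L_{Y\cup\{B_1\}}$, and $L_{Y\cup\{B_2\}}$. Put
\[ g_1=z_1+s_{12}\,\ell_1,\qquad g_2=z_2+s_{21}\,\ell_2. \]
Both functions take the value $z_1(p_1)$ at $p_1$ and the value $z_2(p_2)$ at $p_2$. So $g_1=g_2$ on $L_T$.

We now tilt $g_1$ about $B_1$ until it becomes a member of $\HH$. Let $\lambda$ be the endpoint of the class of $s_{12}$ for which $(\lambda-s_{12})\,\ell_1(p_2)>0$, and let $h_1=z_1+\lambda\ell_1\in\HH$. Then
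\begin{equation}\label{eq:above}
h_1(p_1)=z_1(p_1),\qquad h_1(p_2)>z_2(p_2).
\end{equation}
By general position, $p_2$ lies on an arc of $L_{Y\cup\{B_2\}}$. Property ($*$), with $B=B_1$ and $B'=B_2$, gives a point $x_2\in L_{Y\cup\{B_2\}}$ with
\[ h_1(x_2)=z_2(x_2)<z_C(x_2),\qquad (\lambda-s_{12})\,\ell_1(x_2)>0. \]
The last inequality says that $h_1(x_2)>g_1(x_2)$. Since $g_2(x_2)=z_2(x_2)=h_1(x_2)$, we get $g_2(x_2)>g_1(x_2)$.

Exchanging the indices $1$ and $2$, we obtain a hyperplane $h_2\in\HH$ through $B_2$ and a point $x_1\in L_{Y\cup\{B_1\}}$ with
\[ h_2(p_1)>z_1(p_1),\qquad h_2(x_1)=z_1(x_1)<z_C(x_1),\qquad g_1(x_1)>g_2(x_1). \]
The affine function $g_2-g_1$ on $\Pi$ vanishes on $L_T$ and has opposite signs at $x_1$ and $x_2$. Its zero set is thus exactly $L_T$, and the segment $x_1x_2$ crosses $L_T$ at some point $x$.

Both $h_1$ and $h_2$ take the value $z_1(x_1)$ at $x_1$ and the value $z_2(x_2)$ at $x_2$. So both are smaller than $z_C$ at $x_1$ and $x_2$, and hence at $x$. Also $h_i(p_i)=z_i(p_i)<z_C(p_i)$. Therefore $h_i<z_C$ on the segment $p_ix$, for $i=1,2$, and the union of these two segments contains $p_1p_2$. Finally, by \eqref{eq:above} and its counterpart for $h_2$, both functions exceed $z_A$ at $p_1$ and at $p_2$, and hence on all of $p_1p_2$. So each point of $p_1p_2$ is covered by $h_1$ or by $h_2$.
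\end{proof}

\paragraph{Completing the count.}
The two criteria together leave room for very few uncovered points.

\begin{lemma}\label{le:line}
Fewer than $(D+2+b_T)(k+1)$ flats $B$ of $\Sigma(T,A,C)$ have an uncovered point $p_{T\cup\{B\}}$.
\end{lemma}
\begin{proof}
Suppose otherwise, and split the first $(D+2+b_T)(k+1)$ such flats into consecutive groups of size $k+1$. The first $k$ flats of a group span a run of at least $k$ consecutive flats of $\Sigma(T,A,C)$, and this run contains a pivot. The last flat of the group gives an uncovered point between this pivot and the pivot of the next group. After discarding the pivots that are bad for $T$, we still have $D+2$ pivots $B_0,\ldots,B_{D+1}$, in this order, such that no segment $p_ip_j$ with $i\ne j$ is covered.

Let $1\le i\le D$. By Lemma~\ref{le:ray}, for all $j<i<j'$ the numbers $s_{ij}$ and $s_{ij'}$ lie in a common class of $B_i$. Hence all the numbers $s_{ij}$, $j\ne i$, lie in a single class $I_i$. Since $B_i$ is not bad for $T$, there is a flat $E_i\in T$ such that $I_i$ is not special for $T\setminus\{E_i\}$.

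There are $D$ indices $i$ and only $D-1$ flats in $T$, so $E_i=E_j$ for some $i\ne j$. By Lemma~\ref{le:tent} the segment $p_ip_j$ is covered, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:pierce}]
Let $U$ be a stack that $\HH$ does not pierce, and let $A$ and $C$ be its lowest and highest flats above $p_U$. Since $D\ge3$, it contains a third flat $B$. Put $T=U\setminus\{B\}$. Then $B$ belongs to $\Sigma(T,A,C)$, and $p_U$ is not covered. For each $T$ there are $O(1)$ choices of $A$ and $C$. By Lemmas \ref{le:line} and \ref{le:bad}, the number of unpierced stacks is therefore
\[ O\Big(k\sum_T(1+b_T)\Big)=O\big(kn^{D-1}\big)=O(n^D/r). \qedhere \]
\end{proof}

\section{Applications}\label{sec:app}

\paragraph{Convex decomposition and guarding.}
By a polyhedron we mean here a compact set that is the closure of its interior, and whose boundary is a finite union of $(d-1)$-simplices with pairwise disjoint relative interiors.

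\begin{corollary}
Let $d\ge4$ and $\eps>0$. A polyhedron $P\subset\RR^d$ bounded by $n$ simplices can be partitioned into $O(n^{\gamma_d+\eps})$ convex polytopes with disjoint interiors. In particular, there are $O(n^{\gamma_d+\eps})$ points of $P$ that together see all of $P$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{th:main} to the boundary simplices. A leaf of the BSP avoids $\partial P$, so it lies inside $P$ or outside $P$. The closures of the leaves of the first kind form the partition, and one point in each of them sees the whole piece.
\end{proof}

\paragraph{Simplices of lower dimension.}
For $n$ simplices of dimension $k<d$, projecting to $\RR^{k+1}$ and cutting along the resulting hyperplanes gives a BSP with $O(n^{k+1})$ nodes. For $k=1$ this exponent is attained already in $\RR^3$ \cite{PY90}. In codimension at least two, segments are the last case in which it is attained.

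\begin{corollary}
Let $2\le k\le d-2$ and $\eps>0$. Any $n$ simplices of dimension $k$ in $\RR^d$, possibly intersecting, have a BSP of size $O\big(n^{k+1-\frac1{6k+7}+\eps}\big)$.
\end{corollary}
\begin{proof}
Project the simplices to $\RR^{k+2}$, and choose a $k$-flat containing each image. Run the construction in the proof of Theorem~\ref{th:main} in dimension $k+2$, with these flats in place of the ridges. Omit the free cuts, and keep cutting a cell for as long as it meets one of the flats.

The cells that are cut at a node $v$ lie in distinct cells of the arrangement of the walls of its proper ancestors. So there are $O(\log^{k+2}n)$ of them, and each meets at most $|\EE_v|$ flats. By \eqref{eq:sum}, the size is $O(n^{\gamma_{k+2}+\eps})$. The preimages of the cuts form a BSP in $\RR^d$ for the original simplices, with the same bound on its size.
\end{proof}

\noindent{\bf Remark.}
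Most of the loss in our exponent comes from extending each hyperplane of $\HH$ over all of space, although it is needed only near the segments that it covers. It would be interesting to know whether a local version of the construction gives a BSP of size $O(n^{2+\eps})$ in $\RR^4$. We leave this as an open problem.

\end{document}
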